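\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\OPT}{\texttt{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\pen}{\operatorname{pen}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ok}{\mathsf{ok}}
\newcommand{\ext}{\mathsf{ext}}
\newcommand{\Peel}{\texttt{Peel}}
\newcommand{\Open}{\texttt{Open}}
\newcommand{\Finish}{\texttt{Finish}}

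\title{Near-Tight Bounds for Hierarchical Clustering\\ with Structural Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Prior knowledge about a hierarchical clustering is often given as triplet constraints. For Dasgupta's objective with $n$ points and $k$ such constraints, \citet{CNC} obtained an $O(k\sqrt{\log n})$-approximation. We give an $O(k+\sqrt{\log n})$-approximation, which also covers their regularized objective for conflicting constraints. For feasible constraints, we give an $O(\sqrt{\log n})$-approximation in time $2^{O(k)}\mathrm{poly}(n)$. We then show that the linear dependence on $k$ is essentially optimal in polynomial time: for every $\varepsilon>0$, approximation within $k^{1-\varepsilon}$, or within $n^{1-\varepsilon}$, is NP-hard, even when the similarity graph is an unweighted matching. The main step is a self-contained proof that the minimum weight of a satisfying assignment of a monotone circuit of size $N$ is NP-hard to approximate within $N^{1-\varepsilon}$.
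\end{abstract}

\section{Introduction}

Hierarchical clustering (HC) arranges data points as the leaves of a rooted binary tree, so that similar points share small subtrees. A user often knows part of this tree in advance. Such knowledge can be expressed by \emph{triplet constraints}: the constraint $ab|c$ asks for a cluster that contains $a$ and $b$ but not $c$ \citep{Aho,VD}.

\citet{CNC} initiated the study of approximation algorithms for HC under these constraints. Their main theorem gives the ratio $O(k\alpha_n)$ for $k$ constraints, where $\alpha_n=O(\sqrt{\log n})$ is the approximation ratio for sparsest cut \citep{ARV}. We know of no later improvement, and of no hardness of approximation beyond that inherited from the unconstrained problem. Must the loss from the constraints multiply the loss from graph partitioning? More ambitiously, is there a polylogarithmic approximation for any number of constraints? We answer both questions in the negative, the second assuming $\mathrm{P}\ne\mathrm{NP}$.

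\paragraph{Background on the Objective.}
The input is a graph $G=(V,E,w)$ on $n$ points with similarities $w_{ij}\ge0$. A \emph{tree} is a rooted binary tree with leaf set $V$, and its \emph{clusters} are the leaf sets of its subtrees. \citet{Das} proposed to minimize
\[
\cost(T)=\sum_{ij\in E}w_{ij}\,|T_{ij}|,
\]
where $T_{ij}$ is the smallest cluster containing $i$ and $j$. A tree is \emph{feasible} if it satisfies all $k$ constraints. The algorithm \texttt{BUILD} of \citet{Aho} finds a feasible tree in polynomial time whenever one exists. Except in Section~\ref{sec:reg}, we assume that one exists.

Let $\OPT$ be the minimum cost of a feasible tree, and let $\OPT_0\le\OPT$ be the minimum over all trees. We write $\rho$ for the ratio of any polynomial-time algorithm for the unconstrained problem. One may take $\rho=O(\alpha_n)$ \citep{CC,CKMM}.

\paragraph{Our Results.}
\emph{i}) We give a $(\rho+48k)$-approximation (Theorem~\ref{th:main}). This replaces $O(k\alpha_n)$ by $O(k+\alpha_n)$, and the guarantee holds even against $\OPT_0$. In time $2^{O(k)}\mathrm{poly}(n)$ we obtain the ratio $\rho+32$ (Theorem~\ref{th:fpt}). Thus $O(\log n)$ constraints change the polynomial-time ratio by only an additive constant. The earlier bound matched the unconstrained one only for $k=O(1)$.

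\emph{ii}) When the constraints conflict, the ratio $\rho+48k$ holds for the regularized objective of \citet{CNC}, for which they also gave the ratio $O(k\alpha_n)$ (Theorem~\ref{th:reg}).

\emph{iii}) For every $\varepsilon>0$, the ratios $k^{1-\varepsilon}$ and $n^{1-\varepsilon}$ are NP-hard to achieve (Theorem~\ref{th:hard}). So the exponent of $k$ in (\emph{i}) and (\emph{ii}) is optimal. Moreover, every feasible tree is an $n/2$-approximation, because $2\le|T_{ij}|\le n$. In terms of $n$ alone, \texttt{BUILD} is therefore nearly optimal, although it never reads the similarities.

\emph{iv}) To prove (\emph{iii}), we show that Minimum Monotone Satisfying Assignment (MMSA) for circuits of size $N$ is NP-hard to approximate within $N^{1-\varepsilon}$ (Theorem~\ref{th:mmsa}). The reduction starts from 3SAT and does not use the PCP theorem.

\paragraph{Further related work.}
Unconstrained HC has no constant-factor approximation under the Small-Set Expansion Hypothesis \citep{CC}. Maximizing the number of satisfied triplets is a different problem; see \citet{CM}.

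MMSA was studied by \citet{ABMP}, and \citet{DS} proved it NP-hard to approximate within $2^{\log^{1-o(1)}N}$. For circuits of unbounded depth, \citet{CNW} obtained the factor $N^{1/3-\varepsilon}$ under a planted dense subgraph conjecture. \citet{CMV} gave $\tilde O(N^{1-\delta})$-approximations for every fixed depth, with $\delta>0$ depending on the depth, and sketched integrality gaps that approach $N$ as the depth grows. All earlier NP-hardness factors that we know of are $N^{o(1)}$; see \citet{GLRZ} for a recent account.

\citet{Umans} proved polynomial NP-hardness for a different version of MMSA, in which the circuit computes a monotone function but may contain negations. The idea that a light input should determine a short list of candidate witnesses comes from his work. Our difficulty is to check these candidates without negations, in size nearly linear in the gap. Injective hashing was used to create gaps in monotone circuits by \citet{Marx}, in the parameterized setting. Other borrowed tools are credited where they appear.

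\section{Constrained HC via Unbalanced Cuts}\label{sec:alg}

Call a point a \emph{terminal} if it occurs in a constraint. Let $X$ be the set of terminals and $\kappa=|X|\le3k$. We assume $k\ge1$. Our algorithm shrinks the clusters that contain terminals, one scale at a time. Whatever it peels off is free of constraints and is clustered by an unconstrained algorithm. The peeling uses no sparsest cut, which is why the two losses add.

\paragraph{Notations and Definitions.}
A \emph{split} divides a set $Z$ into two nonempty parts. It \emph{violates} $ab|c$ if $a,b,c\in Z$ and it separates $a$ from $b$. It is \emph{valid} if it violates no constraint. A tree is feasible exactly when all its splits are valid. To \emph{restrict} a split to a set $A$, intersect both parts with $A$, and skip the split if a part becomes empty. Validity depends only on the terminals and is preserved by restriction. A partition of a set is \emph{reachable} if it can be obtained from that set by a sequence of valid splits.

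For a partition $P$ of $V$, let $w(P)$ be the weight of the edges between different parts. Let $w(\partial S)$ be the weight of the edges leaving $S$. As in \citet{CC}, $T(t)$ denotes the partition of $V$ into the maximal clusters of $T$ of size at most $t$. The set of \emph{scales} $\cS=\{1,2,4,\dots\}$ consists of the powers of two that are smaller than $n$.

\begin{algorithm}[ht]
\caption{\Peel}
\begin{algorithmic}[1]
\REQUIRE A tree $T_0$ and, for each $t\in\cS$, a sequence of splits producing a partition $P_t$ of $V$. The partition $P_1$ consists of singletons.
\STATE Start with the single cluster $V$.
\FOR{$t\in\cS$ in decreasing order}
\STATE To each current cluster $A$ that contains a terminal, apply the splits of $P_t$ restricted to $A$.
\ENDFOR
\STATE Complete each remaining cluster $A$ by the splits of $T_0$ restricted to $A$.
\end{algorithmic}
\end{algorithm}

\paragraph{Analysis of \Peel.}
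Two choices of the partitions $P_t$ give the two results of this section.

\begin{theorem}\label{th:main}
Given a weighted graph, $k$ feasible triplet constraints and any tree $T_0$, one can compute in polynomial time a feasible tree of cost at most $\cost(T_0)+48k\cdot\OPT_0$. In particular, constrained HC has a polynomial-time approximation with ratio $\rho+48k=O(k+\alpha_n)$.
\end{theorem}

\begin{theorem}\label{th:fpt}
On the same input, one can compute a feasible tree of cost at most $\cost(T_0)+32\cdot\OPT$ in time $3^{\kappa}\le 27^k$ times a polynomial in the input size.
\end{theorem}

\paragraph{Overview of the Analysis.}
At scale $t$, the parts of $T(t)$ that contain terminals cover at most $\kappa t$ points. Hence there is a cheap cut with all terminals on a side of size $O(kt)$. A similar shift of scales by a factor $\Theta(k)$ appears in \citet{CNC}. The new observation is that we need only an \emph{upper} bound on the size of this side, and such cuts can be found with constant loss. With more time, dynamic programming also chooses how to separate the terminals, and the shift disappears.

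We use one fact and two lemmas.

\begin{fact}[\textbf{Decomposition by scales}]\label{fact:scales}
Every tree $T$ satisfies $\sum_{t\in\cS}t\cdot w(T(t))\le2\cost(T)$.
\end{fact}
\begin{proof}
The edge $ij$ is cut by $T(t)$ exactly when $t<|T_{ij}|$. These scales sum to less than $2|T_{ij}|$.
\end{proof}

The first lemma is the threshold rounding of \citet{HKPS}, in the form that we need. Its proof is in the supplementary materials.

\begin{lemma}[\textbf{Unbalanced cuts}]\label{lem:cut}
Given $\emptyset\ne Y\subseteq X$ and $b\ge|Y|$, one can find in polynomial time a set $S\subseteq V$ with $S\cap X=Y$ and $|S|\le2b$, such that $w(\partial S)\le2w(\partial S^*)$ for every $S^*$ with $S^*\cap X=Y$ and $|S^*|\le b$.
\end{lemma}

\begin{lemma}[\textbf{Combining the scales}]\label{lem:combine}
Let $T$ be a tree and $\beta,\eta\ge1$. Suppose that, for every $t\in\cS$, each part of $P_t$ meeting $X$ has size at most $\beta t$, and $w(P_t)\le\eta\, w(T(t))$. Then the output of \Peel\ costs at most $\cost(T_0)+4\beta\eta\cost(T)$. It is feasible if the splits producing all the $P_t$ are valid.
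\end{lemma}
\begin{proof}
At the start of round $t$, every cluster containing a terminal has size at most $2\beta t$. In the first round this follows from $n\le2t$. In later rounds the cluster lies in a part of $P_{2t}$. Every edge cut in round $t$ is cut by $P_t$. By Fact~\ref{fact:scales}, the loop therefore costs at most
\[
\sum_{t\in\cS}2\beta t\cdot w(P_t)\le4\beta\eta\cost(T).
\]
An edge $ij$ that survives the loop inside a cluster $A$ is cut in the cluster $(T_0)_{ij}\cap A$. So the last step costs at most $\cost(T_0)$. After the loop every terminal is a singleton, so the last step violates no constraint. The splits in the loop are restrictions of the given ones.
\end{proof}

In both theorems, we produce $P_1$ by first separating $X$ from $V\setminus X$ (if the latter is nonempty). We then follow a feasible tree $T_X$ on $X$, found by \texttt{BUILD}, and any tree on $V\setminus X$. Note that $P_1=T(1)$ for every tree $T$.

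\begin{proof}[Proof of Theorem~\ref{th:main}]
For each scale $t\ge2$, apply Lemma~\ref{lem:cut} with $Y=X$ and $b=\kappa t$ to get a set $S_t$. Let $P_t=\{S_t,V\setminus S_t\}$, omitting an empty part. This split is valid because it separates no terminals.

Let $T$ be an unconstrained optimum, and let $S^*$ be the union of the parts of $T(t)$ that meet $X$. Then $X\subseteq S^*$, $|S^*|\le\kappa t$ and $w(\partial S^*)\le w(T(t))$. Hence Lemma~\ref{lem:combine} applies with $\beta=2\kappa$ and $\eta=2$, and $4\beta\eta=16\kappa\le48k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fpt}]
Fix a scale $t\ge2$. For every nonempty $Y\subseteq X$ with $|Y|\le t$, apply Lemma~\ref{lem:cut} with $b=t$ to get $S_Y$, and put $\delta(Y)=w(\partial S_Y)$. Put $\delta(Y)=\infty$ if $|Y|>t$. The recurrence
\[
f(Y)=\min\Bigl\{\delta(Y),\ \min_{\text{valid splits }(Y',Y'')\text{ of }Y}\bigl(f(Y')+f(Y'')\bigr)\Bigr\}
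\]
examines at most $3^\kappa$ splits in total. It yields a reachable partition $Y_1,\dots,Y_q$ of $X$ that minimizes $\sum_i\delta(Y_i)$.

Let $T$ be a constrained optimum. The nonempty sets $Z\cap X$ with $Z\in T(t)$ form a reachable partition of $X$, and each satisfies $\delta(Z\cap X)\le2w(\partial Z)$. Therefore $\sum_i\delta(Y_i)\le4w(T(t))$.

Put $B_i=S_{Y_i}\setminus\bigcup_{j<i}S_{Y_j}$, so that $B_i\cap X=Y_i$ and $|B_i|\le2t$. Let $P_t$ consist of the sets $B_i$ and the rest of $V$. To reach $P_t$ by valid splits, first split off the rest, which has no terminal, and then separate the $B_i$ in the same way as the $Y_i$. An edge cut by $P_t$ leaves the first set $S_{Y_i}$ that contains one of its endpoints. Thus $w(P_t)\le4w(T(t))$, and Lemma~\ref{lem:combine} applies with $\beta=2$ and $\eta=4$.
\end{proof}

\begin{remark}
Taking $T_0$ optimal in Theorem~\ref{th:main} gives $\OPT\le(48k+1)\OPT_0$. This is tight up to the constant. Take points $v_1,\dots,v_{k+2}$, the single unit edge $v_1v_{k+2}$, and the constraints $v_1v_{i-1}|v_i$ for $3\le i\le k+2$. Then $\OPT_0=2$ and $\OPT=k+2$.
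\end{remark}

\section{Conflicting Constraints and Regularization}\label{sec:reg}

Now allow the constraints to be infeasible, and give each one a penalty $\pi_{ab|c}\ge0$. The regularized objective of \citet{CNC}, with their parameter $\lambda$ absorbed into the penalties, is $\cost(T)+\pen(T)$, where
\[
\pen(T)=\sum_{ab|c\text{ violated by }T}\pi_{ab|c}\,|T_{ab}|.
\]
The algorithm of Theorem~\ref{th:main} keeps the terminals together until they form a cluster of their own. So we only need to change $T_X$. We use recursive minimum cuts, as in \citet{GJLO}.

\begin{theorem}\label{th:reg}
The regularized objective has a polynomial-time $(\rho+48k)$-approximation.
\end{theorem}
\begin{proof}
For $A\subseteq X$ with $|A|\ge2$, form a multigraph on $A$ with an edge $ab$ of weight $\pi_{ab|c}$ for each constraint $ab|c$ contained in $A$. Let $\mu(A)$ be the value of its minimum cut. Build $T_X$ from the top down by splitting every cluster along such a cut. Run the algorithm of Theorem~\ref{th:main} with this $T_X$ and a $\rho$-approximate $T_0$, and call the output $T'$. The cost analysis is unchanged, so $\cost(T')\le(\rho+48k)\OPT_0$. Also, $\pen(T')=\sum_A|A|\,\mu(A)$, where $A$ ranges over the $\kappa-1$ non-singleton clusters of $T_X$.

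Let $T$ be any tree, and fix one such $A$. The smallest cluster of $T$ containing $A$ has size at least $|A|$. Its split divides $A$, so it violates constraints of total penalty at least $\mu(A)$. Hence $\pen(T)\ge|A|\,\mu(A)$. Summing over $A$ gives $\pen(T')\le3k\pen(T)$, and the theorem follows.
\end{proof}

\section{Limits of Approximation}\label{sec:hard}

We now show that, in polynomial time, the dependence on $k$ cannot be reduced to a smaller power.

\begin{theorem}\label{th:hard}
For every $\varepsilon\in(0,1)$, constrained HC is NP-hard to approximate within $n^{1-\varepsilon}$, even when the constraints are feasible, $k\le n$, and the edges have unit weight and form a matching. In particular, it is NP-hard to approximate within $k^{1-\varepsilon}$. Unless NP has quasi-polynomial-time algorithms, no polynomial-time algorithm achieves the ratio $n/2^{(\log n)^{5/6}}$ on these instances.
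\end{theorem}

The proof passes through MMSA. A \emph{monotone circuit} $C$ has AND and OR gates of fan-in two, no constants, and one output gate. Its \emph{size} is the number of inputs and gates. Let $\opt(C)$ be the least number of ones in a satisfying input.

\begin{theorem}\label{th:mmsa}
Given a 3-CNF formula $\varphi$ with $\nu\ge3$ variables and an integer $s\ge2$, one can compute an integer $N>12s$ with $\log N=O(s^4\log(s\nu))$ and a monotone circuit $C$ of size at most $N$, in time $\mathrm{poly}(N,|\varphi|)$, such that
\[
\varphi\text{ satisfiable}\ \Rightarrow\ \opt(C)\le N^{2/s},\qquad
\varphi\text{ unsatisfiable}\ \Rightarrow\ \opt(C)\ge N^{1-5/s}.
\]
Hence MMSA for circuits of size $N$ is NP-hard to approximate within $N^{1-\varepsilon}$, for every $\varepsilon\in(0,1)$.
\end{theorem}

\begin{proposition}\label{prop:red}
Given a monotone circuit $C$ of size at most $N$ and an integer $L\ge1$, one can construct in time $\mathrm{poly}(N^L)$ a feasible instance with $k\le n\le6N^L$, whose edges have unit weight and form a matching, such that
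\[
\tfrac12\, n\cdot\opt(C)^L\ \le\ \OPT\ \le\ LN\cdot n\cdot\opt(C)^L .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:hard}]
Apply the two reductions with $L=s\ge10$. If $\varphi$ is satisfiable, then $\OPT\le snN^3$. Otherwise $\OPT\ge nN^{s-5}/2$. The ratio of these bounds is
\[
\frac{N^{s-8}}{2s}>6N^{s-9}\ge(6N^s)^{1-9/s}\ge n^{1-9/s}.
\]
For a constant $s\ge9/\varepsilon$, the reduction takes polynomial time. For $s=\lceil\log^2\nu\rceil$, it takes quasi-polynomial time, and $\log n=O(s^{5.5})\le(s/9)^6$ for large $\nu$. In that case $n^{9/s}\le2^{(\log n)^{5/6}}$.
\end{proof}

\paragraph{Overview of the Reductions.}
Imagine questioning a prover about an assignment of $\varphi$. We may ask for a bit, or for a hash value of a prefix, and we remember at most $m$ answers at a time. The input of the circuit lists the memory states that the prover is allowed to use. The circuit checks that the prover can stay locally consistent within this list. This is a bounded-round version of the existential pebble game of \citet{KV}. There are few questions and many possible answers, so an honest prover needs a tiny fraction of all states.

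If $\varphi$ is unsatisfiable, we show that from any state with enough free memory, some question must have a very large number of allowed answers. Otherwise only a few prefixes fit the allowed answers, a short fingerprint identifies each of them, and we can trace a lie back to the empty prefix. Branching on such questions repeatedly yields $N^{1-O(1/s)}$ states. This alternative between branching and decoding resembles the conditioning step of \citet{BRS}.

In the second reduction, triplet constraints simulate gates. A single copy of the circuit would force a tree to cut $\opt(C)$ edges near its root. We compose the circuit with itself, as \citet{ABMP} did to amplify hardness. Here composition serves a different purpose: it makes the \emph{rest} of the tree cheap.

\paragraph{Reduction from 3SAT to MMSA.}
Choose a prime $p$ with $2(2s\nu)^s\le p\le4(2s\nu)^s$ and a generator $\gamma$ of $\F_p^*$. Both can be found by exhaustive search. Set
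\[
\ell=4s+2,\quad d=2\ell+4,\quad m=sd,\quad D=(\nu+1)(\ell+3),\quad R=(m-d)D,\quad N=p^{(s+3)m}.
\]
Since $p\ge8s^2\nu^2$, each of $m$, $D$, $\nu^2$ and $12s$ is less than $p$. Also, $\log N=O(s^4\log(s\nu))$.

For a string $u\in\{0,1\}^j$ with $0\le j\le\nu$, and for $y\in\F_p$, define
\[
f_u(Y)=\sum_{i=1}^ju_iY^{i-1},\qquad
H_y(u)=\bigl(f_u(y),f_u(\gamma y),\dots,f_u(\gamma^{s-1}y)\bigr)\in\F_p^s .
\]
Put $e_{j,y}=H_y(0^{j-1}1)$. Appending a bit $b$ to a string $u$ of length $j-1$ gives $H_y(ub)=H_y(u)+b\,e_{j,y}$. The map $u\mapsto(H_y(u))_y$ is a folded Reed--Solomon encoding. The following bound is an instance of the argument of \citet{GR}; the supplementary materials contain a proof.

\begin{lemma}[\textbf{List recovery}]\label{lem:list}
Let $j\le\nu$, and for each $y\in\F_p$ let $\Lambda_y\subseteq\F_p^s$ have size at most $p^{s-1}$. At most $p^s$ strings $u\in\{0,1\}^j$ satisfy $H_y(u)\in\Lambda_y$ for all $y$.
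\end{lemma}

There are two kinds of \emph{questions}. The bit question $j$, for $1\le j\le\nu$, has answers in $\{0,1\}$. The hash question $(j,y)$, for $0\le j\le\nu$ and $y\in\F_p$, has answers in $\F_p^s$. A \emph{record} is a pair $(Q,a)$ of a question and an answer, and its \emph{index} is the number $j$ in the question. A string $u$ of length at least $j$ \emph{agrees} with the record if $a=u_j$ for a bit question, or $a=H_y(u_1\cdots u_j)$ for a hash question. It agrees with a set of records if it agrees with all of them.

A \emph{state} is a set of at most $m$ records. It is \emph{legal} if the following hold.
\begin{itemize}
\item[(L1)] It contains at most one answer to each question.
\item[(L2)] Its answers to questions $(0,y)$ are zero.
\item[(L3)] If it answers $(j,y)$, $(j-1,y)$ and the bit question $j$ by $a$, $a'$ and $b$, then $a=a'+b\,e_{j,y}$.
\item[(L4)] Its bit records do not falsify all the literals of a clause of $\varphi$.
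\end{itemize}

The circuit $C$ has an input $x_\sigma$ for every state $\sigma$, legal or not. Let $\bot$ be the AND of all inputs; it stands in for the constant $0$. Define
\begin{align*}
\ext_0(\sigma)&=\begin{cases}x_\sigma&\text{if $\sigma$ is legal},\\ \bot&\text{otherwise},\end{cases}\\
\ok_t(\sigma)&=\bigwedge_{\tau\subseteq\sigma}\ext_t(\tau)&&(0\le t\le R),\\
\ext_{t+1}(\sigma)&=\begin{cases}\ok_t(\sigma)\wedge\bigwedge_Q\bigvee_a\ok_t\bigl(\sigma\cup\{(Q,a)\}\bigr)&\text{if }|\sigma|<m,\\ \ok_t(\sigma)&\text{if }|\sigma|=m\end{cases}&&(0\le t<R).
\end{align*}
Here $Q$ ranges over all questions and $a$ over all answers to $Q$. The output is $\ok_R(\emptyset)$.

Fix an input $x$ that is not all ones, so that $\bot=0$. Let $\cA_t=\{\sigma:\ok_t(\sigma)=1\}$. The definitions give three properties.
\begin{itemize}
\item[(P1)] Every $\sigma\in\cA_0$ is legal and has $x_\sigma=1$.
\item[(P2)] Each $\cA_t$ is closed under subsets, and $\cA_{t+1}\subseteq\cA_t$.
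\item[(P3)] If $\sigma\in\cA_{t+1}$ and $|\sigma|<m$, then every question $Q$ has an answer $a$ with $\sigma\cup\{(Q,a)\}\in\cA_t$.
\end{itemize}
The next lemma is the core of the lower bound.

\begin{lemma}[\textbf{Branching}]\label{lem:branch}
Suppose that $\varphi$ is unsatisfiable, $0\le t\le R-D$, $\sigma\in\cA_{t+D}$ and $|\sigma|\le m-d$. Then some question $Q$ has more than $p^{s-1}$ answers $a$ with $\sigma\cup\{(Q,a)\}\in\cA_t$.
\end{lemma}
\begin{proof}
Suppose not. Then each set $\Lambda_{j,y}=\{a:\sigma\cup\{((j,y),a)\}\in\cA_t\}$ has size at most $p^{s-1}$. Let $\cL_0$ consist of the empty string. For $1\le j\le\nu$, put
\[
\cL_j=\{u\in\{0,1\}^j:H_y(u)\in\Lambda_{j,y}\text{ for all }y\},\qquad
\cC_j=\{ub:u\in\cL_{j-1},\ b\in\{0,1\}\}.
\]
By Lemma~\ref{lem:list}, $|\cC_j|\le2p^s$.

\emph{Fingerprints.} Two distinct strings of the same length have the same value under $H_y$ for at most a fraction $\nu/p\le p^{-1/2}$ of all $y$. Choose $y_1,\dots,y_\ell\in\F_p$ independently at random. The probability that $u\mapsto(H_{y_1}(u),\dots,H_{y_\ell}(u))$ fails to be injective on some $\cC_j$ is at most $\nu\cdot2p^{2s}\cdot p^{-\ell/2}=2\nu/p<1$. Fix a choice that is injective on every $\cC_j$. A \emph{$j$-fingerprint} is a set of records answering $(j,y_1),\dots,(j,y_\ell)$. At most one string of $\cC_j$ agrees with a given $j$-fingerprint.

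\emph{The invariant.} We maintain a set $\tau$ of records, initially empty. Suppose that $\sigma\cup\tau\in\cA_{t'+1}$ and $|\tau|<d$. By (P3), we may \emph{ask} any question, that is, add an answer to it to $\tau$ so that $\sigma\cup\tau\in\cA_{t'}$. By (P2), we may delete records from $\tau$ at no cost. We will ask at most $D$ questions. Hence $\sigma\cup\tau$ always belongs to $\cA_t$. In particular it is legal, and every answer to a question $(j,y)$ lies in $\Lambda_{j,y}$.

We establish the following for $j=\nu,\nu-1,\dots,1$ in turn.
\begin{quote}
$I(j)$: The set $\tau$ consists of a $j$-fingerprint, together with either at most three bit records of index at most $j$, or one further hash record of index $j$. No string of $\cC_j$ agrees with $\tau$.
\end{quote}

\emph{The start.} Ask for a $\nu$-fingerprint. If no string of $\cC_\nu$ agrees with it, $I(\nu)$ holds. Otherwise exactly one string $u$ does. Ask for the variables of a clause that $u$ falsifies. By (L4), some answer disagrees with $u$, and $I(\nu)$ holds. This takes at most $\ell+3$ questions.

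\emph{The step.} Assume $I(j)$. Ask the bit question $j$, and let $b$ be its answer, which is unique by (L1). For every question $(j,y)$ answered in $\tau$, ask $(j-1,y)$. These are at most $\ell+2$ questions. Even if each adds a new record, $\tau$ ends with at most $2\ell+4=d$ records, so all of them can be asked.

Let $\tau'$ be the set of records of $\tau$ with index less than $j$. We claim that
\begin{equation}\label{eq:none}
\text{no string of $\cL_{j-1}$ agrees with $\tau'$.}
\end{equation}
Indeed, suppose that $u\in\cL_{j-1}$ does. Then $ub\in\cC_j$ agrees with $\tau'$ and with the bit record of index $j$. By (L3), it agrees with every hash record of index $j$ in $\tau$. This contradicts $I(j)$.

If $j=1$, then $\tau'$ contains only hash records of index $0$. The empty string agrees with them by (L2). This contradicts \eqref{eq:none} and ends the proof.

If $j>1$, replace $\tau$ by $\tau'$, which has the form required by $I(j-1)$. If no string of $\cC_{j-1}$ agrees with it, $I(j-1)$ holds. Otherwise let $u\in\cC_{j-1}$ agree with it. Then $u$ is the only string of $\cC_{j-1}$ that agrees with the fingerprint. By \eqref{eq:none}, $u\notin\cL_{j-1}$, so $H_y(u)\notin\Lambda_{j-1,y}$ for some $y$. Delete everything from $\tau$ except the fingerprint, and ask $(j-1,y)$. The answer lies in $\Lambda_{j-1,y}$, so it disagrees with $u$. Now $I(j-1)$ holds.

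The start and each of the $\nu$ steps use at most $\ell+3$ questions, for a total of at most $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mmsa}]
\emph{Size.} There are $\nu+(\nu+1)p<p^2$ questions, and hence fewer than $M=p^{s+2}$ records. So there are at most $M^i$ sets of at most $i$ records. The inputs and $\bot$ contribute at most $2M^m$ to the size. For each $t$, the values $\ok_t$ need at most $(2^m-1)M^m$ gates, and the values $\ext_t$ need at most $M\cdot M^{m-1}$ gates. Since $R+2\le mD\le p^2$, the size is at most
\[
(R+2)2^mM^m\le p^22^mM^m\le p^mM^m=N.
\]

\emph{Completeness.} Let $u$ satisfy $\varphi$, and set $x_\sigma=1$ exactly when $u$ agrees with $\sigma$. There are at most $p^{2m}\le N^{2/s}$ such states. They are legal and closed under subsets, and those of size less than $m$ can be extended by an answer to any question. By induction on $t$, all of them have $\ext_t=\ok_t=1$. So $C(x)=1$.

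\emph{Soundness.} Let $\varphi$ be unsatisfiable and $C(x)=1$. If $x$ is all ones, its weight is at least $p^{sm}$, the number of ways to answer $m$ fixed hash questions. Otherwise $\emptyset\in\cA_R$. Starting from $\emptyset$, apply Lemma~\ref{lem:branch} repeatedly. This gives a branching process of depth $m-d$ whose states at depth $i$ lie in $\cA_{R-iD}$ and have at most $i$ records. It ends in at least $p^{(s-1)(m-d)}$ branches, each with a state in $\cA_0$. Two branches answer differently the question at which they diverge, so their final states are distinct by (L1). By (P1), all these states have $x_\sigma=1$.

Finally, $(s-1)(m-d)=(s-1)^2d\ge(s-2)m$. In both cases the weight of $x$ is at least $p^{(s-2)m}=N^{1-5/(s+3)}\ge N^{1-5/s}$.
\end{proof}

\paragraph{Reduction from MMSA to Constrained HC.}
Following \citet{CNC}, call $\{a,b\}$ the \emph{base} of the constraint $ab|c$, and call $c$ its \emph{key}.

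\begin{fact}[\textbf{Closure}]\label{fact:closed}
If a cluster of a feasible tree contains the key of a constraint and one point of its base, then it contains the other point too.
\end{fact}
\begin{proof}
Some cluster $B$ contains the base but not the key. The given cluster meets $B$ and is not contained in $B$, so it contains $B$.
\end{proof}

We define \emph{units} of levels $0,\dots,L$. Every unit $U$ has a \emph{root} point $r_U$ and an \emph{output} point $o_U$. A unit of level $0$ consists of these two points, joined by an edge of weight one. There are no other edges in the construction.

A unit $U$ of level $i\ge1$ has a new root $r=r_U$. For each input $v$ of $C$, it contains a separate unit $U_v$ of level $i-1$, whose root we also call $v$. For each gate $g$ of $C$, it contains two new points $g$ and $g'$. The point $o_U$ is the point $g$ of the output gate. Besides the constraints of the units $U_v$, it has the constraints
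\[
\begin{array}{ll}
v\,r\,|\,o_{U_v}&\text{for each input }v,\\[2pt]
r\,g\,|\,a\quad\text{and}\quad r\,g\,|\,b&\text{for each gate }g=a\wedge b,\\[2pt]
r\,g'\,|\,a\quad\text{and}\quad g'g\,|\,b&\text{for each gate }g=a\vee b.
\end{array}
\]
A node of the circuit should be thought of as false as long as its point stays with the root.

The instance consists of one unit $U^*$ of level $L$ and $|U^*|$ \emph{dummy} points. Each dummy point $z$ comes with the constraint $r_{U^*}z\,|\,o_{U^*}$.

\begin{proof}[Proof of Proposition~\ref{prop:red}]
The sizes $n_i$ of the units satisfy $n_0=2$ and $n_i\le1+Nn_{i-1}$. As $N\ge2$, this gives $n_i\le3N^i-1$, and $n=2n_L\le6N^L$. Charge the constraint of an input to $v$, the two constraints of a gate to $g$ and $g'$, and each remaining constraint to its dummy point. No point is charged twice, so $k\le n$. Write $K=\opt(C)\ge1$.

\emph{Lower bound.} Let $T$ be feasible, and write $a\sim b$ if $a$ and $b$ lie in the same part of $T(n/2)$. We claim that if a unit $U$ of level $i$ has $r_U\not\sim o_U$, then $T(n/2)$ cuts at least $K^i$ of its edges. This is clear for $i=0$.

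For $i\ge1$, set $x_v=1$ exactly when $v\not\sim o_{U_v}$. We show, in topological order and using Fact~\ref{fact:closed}, that every node that is false under $x$ lies in the part of $r$. A false input has $v\sim o_{U_v}$, and hence $v\sim r$. A false gate $g=a\wedge b$ has $a\sim r$ or $b\sim r$, and hence $g\sim r$. A false gate $g=a\vee b$ has $a\sim b\sim r$; its first constraint gives $g'\sim r$, and then its second gives $g\sim r$. Since $o_U\not\sim r$, we get $C(x)=1$. So at least $K$ inputs are true, and the claim follows by induction.

If $r_{U^*}\sim o_{U^*}$, their part would also contain all $n/2$ dummy points, which is impossible. So $T(n/2)$ cuts at least $K^L$ edges, and each of them costs more than $n/2$.

\emph{Upper bound.} Fix a satisfying input $x$ of weight $K$. We build a feasible tree from the top down, using two recursive procedures. When we work on a unit $U$, the symbol $Z$ denotes the current cluster containing $r_U$.

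The procedure $\Open(U)$ starts with $U\subseteq Z$. It splits off from $Z$ a sequence of subsets of $U\setminus\{r_U\}$, after which $o_U\notin Z$. At level $0$, it splits off $\{o_U\}$. This is valid because $o_U$ lies in no base, and it cuts one edge. At higher levels we use three moves. To check their validity, note that $r_U$ is the only point of $U$ that lies in the base of a constraint outside $U$.
\begin{itemize}
\item[(M1)] Let $v$ be an input with $U_v\subseteq Z$. Run $\Open(U_v)$, and then split off $Z\cap U_v$. The only base with exactly one point in $U_v$ is $\{v,r\}$, and its key $o_{U_v}$ has left $Z$. So this last split is valid. It cuts no edge.
\item[(M2)] Let $g=a\wedge b$ with $a,b\notin Z$, or let $g=a\vee b$ with $a\notin Z$. Split off $Z\cap\{g,g'\}$ if it is nonempty. The only base that this can separate is $\{r,g\}$ in the first case and $\{r,g'\}$ in the second. The corresponding keys have left $Z$, so the split is valid.
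\item[(M3)] Let $g=a\vee b$ with $g\in Z$ and $b\notin Z$. Split off $\{g\}$. The only base containing $g$ is $\{g',g\}$, and its key is $b$. So the split is valid.
\end{itemize}
Moves (M2) and (M3) cut no edges. At level $i\ge1$, $\Open(U)$ removes from $Z$ the nodes that are true under $x$, in topological order. It uses (M1) for inputs. When a true gate is reached, its true predecessors have already left $Z$, so (M2) or (M3) applies. As $C(x)=1$, the point $o_U$ leaves $Z$. By induction, $\Open(U)$ cuts exactly $K^i$ edges. Afterwards $Z\cap U$ consists of $r$, the whole units $U_v$ of the false inputs, and some of the points $g,g'$.

The procedure $\Finish(U)$ is called after $\Open(U)$, once this remainder has become a cluster of its own. At level $0$ the remainder is a singleton, and there is nothing to do. At level $i\ge1$, it applies (M1) to all false inputs, and then (M2) to all gates in topological order. This leaves $Z=\{r\}$. It cuts at most $NK^{i-1}$ edges, each in a cluster of size at most $|U|$. Every $U_v$ has now been opened, and its remainder has been split off. The procedure ends by calling $\Finish(U_v)$ for every input $v$.

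To build the tree, run $\Open(U^*)$ on $V$. Then split off the set of dummy points, which is valid because $o_{U^*}$ has left. Then run $\Finish(U^*)$. The non-singleton clusters that remain are pairs $\{g,g'\}$ and the set of dummy points. They contain no edge and no constraint, so we complete them arbitrarily. All splits are valid, so the instance is feasible. The units of each level are disjoint subsets of $U^*$. Hence the cost is at most
\[
nK^L+\sum_{i=1}^L\frac n2\cdot NK^{i-1}\le LN\cdot nK^L.\qedhere
\]
\end{proof}

\begin{remark}
Hardness does not require $k$ to be close to $n$. Adding isolated, unconstrained points does not change $\OPT$. So the factor $k^{1-\varepsilon}$ is NP-hard even when $k\le n^{\delta}$, for any fixed $\delta>0$. Padding to $2^{\lceil\sqrt\nu\,\rceil}$ points shows that, under the Exponential Time Hypothesis, it cannot be achieved in polynomial time even when $k\le(\log n)^{c}$, for a constant $c=c(\varepsilon)$. Thus the polynomial-time range $k=O(\log n)$ of Theorem~\ref{th:fpt} cannot be extended to all polylogarithmic $k$.
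\end{remark}

\begin{remark}
Theorem~\ref{th:hard} also holds for the regularized objective. Give every constraint the penalty $n^3$. A feasible tree of the hard instance costs at most $n^2/2$, so every $n$-approximate solution is feasible.
\end{remark}

\section{Conclusion}

For Dasgupta's objective, $k$ triplet constraints increase the achievable approximation ratio by at most an additive $O(k)$. With time $2^{O(k)}\mathrm{poly}(n)$, they increase it by at most a constant. In polynomial time a ratio of $k^{1-\varepsilon}$ is impossible unless $\mathrm P=\mathrm{NP}$, so the optimal exponent is $1$, both in $k$ and in $n$. Our bounds leave a subpolynomial gap. For example, we do not know whether the ratio $O(\alpha_n+k/\log n)$ is achievable in polynomial time.

\appendix
\section{Supplementary Materials}

\subsection{Deferred proof from Section~\ref{sec:alg}}

\begin{proof}[Proof of Lemma~\ref{lem:cut}]
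By linear programming, minimize $\sum_{ij\in E}w_{ij}|z_i-z_j|$ over $z\in[0,1]^V$, subject to $z=1$ on $Y$, $z=0$ on $X\setminus Y$, and $\sum_iz_i\le b$. The indicator vector of every admissible $S^*$ is feasible, so the optimum is at most $w(\partial S^*)$.

For $\theta\in(1/2,1]$, the set $S_\theta=\{i:z_i\ge\theta\}$ satisfies $S_\theta\cap X=Y$ and $|S_\theta|\le2b$. For a uniformly random $\theta$, the edge $ij$ leaves $S_\theta$ with probability at most $2|z_i-z_j|$. There are at most $n$ distinct sets $S_\theta$, and we return one with the lightest boundary.
\end{proof}

\subsection{Deferred proof from Section~\ref{sec:hard}}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
Let $h=\lceil p/(2s\nu)\rceil$. Then $h\le p$ and $h^s\ge p^s/(2s\nu)^s\ge2p^{s-1}$. Consider the polynomials $\Psi(Y,Z_0,\dots,Z_{s-1})$ over $\F_p$ of degree at most $(p-1)/2$ in $Y$ and less than $h$ in each $Z_i$. They form a space of dimension $h^s(p+1)/2>p^s$. There are at most $p^s$ points $(y,a)$ with $a\in\Lambda_y$, so some nonzero $\Psi$ vanishes at all of them.

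Suppose that $H_y(u)\in\Lambda_y$ for all $y$. The univariate polynomial
\[
\Psi\bigl(Y,f_u(Y),f_u(\gamma Y),\dots,f_u(\gamma^{s-1}Y)\bigr)
\]
vanishes on $\F_p$ and has degree at most $(p-1)/2+s(h-1)(\nu-1)<p$. So it is the zero polynomial.

Let $\xi$ be a root of $Y^{p-1}-\gamma$ in the algebraic closure of $\F_p$. Then $\xi^{p^i}=\gamma^i\xi$ for all $i\ge0$. Thus $\xi$ has $p-1$ distinct conjugates, and no nonzero polynomial over $\F_p$ of degree less than $p-1$ vanishes at it. Moreover, $f_u(\gamma^i\xi)=f_u(\xi)^{p^i}$. Hence $f_u(\xi)$ is a root of
\[
\Phi(Z)=\Psi\bigl(\xi,Z,Z^p,\dots,Z^{p^{s-1}}\bigr).
\]
Since $h\le p$, distinct monomials in $Z_0,\dots,Z_{s-1}$ become distinct powers of $Z$, with exponents less than $p^s$. Their coefficients in $\Psi$ are polynomials in $Y$ of degree less than $p-1$, not all zero. So $\Phi$ is nonzero and has fewer than $p^s$ roots. Finally, $u\mapsto f_u(\xi)$ is injective on $\{0,1\}^j$, because $\deg f_u<\nu\le p-1$.
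\end{proof}

\end{document}
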